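\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\conj}{\mathrm{conj}}
\newcommand{\Pin}{\mathrm{Pin}(2)}

\begin{document}

\title{On Hilbert's nest inequality for flexible curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F \subset \CP^2$ be a flexible curve of degree $d$ in the sense of Viro. We prove that any two nests of $F$ together contain at most $d/2$ ovals. Thus the restriction that B\'ezout's theorem for lines places on a real algebraic curve follows from the smooth topology of its complexification. We also show that $F$ has at most $4d^2/k^2$ disjoint nests of depth $k$, which is optimal up to the constant, and we determine the real schemes of flexible curves of degree $7$, apart from one case. The main tool is an adjunction inequality for surfaces that are invariant under an involution with isolated fixed points.
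\end{abstract}

\maketitle

\section{Introduction}

The first part of Hilbert's sixteenth problem asks how the components of a non-singular real algebraic curve of degree $d$ can be arranged in $\RP^2$. Many of the known restrictions depend only on a few topological properties of the set of complex points. Viro \cite{vir2} made these properties into a definition. Let $\conj : \CP^2 \to \CP^2$ be complex conjugation. A {\em flexible curve of degree $d \ge 1$} is a closed, connected, oriented, smoothly embedded surface $F \subset \CP^2$ such that:
\begin{itemize}
\item[(F1)]{$F$ represents $d$ times the class of a line,}
\item[(F2)]{$F$ has genus $(d-1)(d-2)/2$,}
\item[(F3)]{$F$ is invariant under $\conj$,}
\item[(F4)]{along $\R F = F \cap \RP^2$, the field of tangent planes of $F$ can be deformed through $\conj$-invariant planes to the field of complex lines tangent to $\R F$.}
\end{itemize}
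By (F1), $\conj$ reverses the orientation of $F$, so $\R F$ is a union of disjoint circles. Its isotopy class in $\RP^2$ is the {\em real scheme} of $F$. A component which bounds a disc in $\RP^2$ is an {\em oval}. A {\em nest of depth $k$} is a set of $k$ ovals whose discs are totally ordered by inclusion. We write $h_m(F)$ for the largest number of ovals in a union of at most $m$ nests.

We begin by recalling one of the oldest restrictions in the subject:

\begin{theorem}[Hilbert \cite{hil}]\label{thm:hil}
If $F$ is a non-singular real algebraic curve of degree $d$, then $h_2(F) \le d/2$.
\end{theorem}

Indeed, a line through the innermost discs of two nests meets each of their ovals at least twice, and it meets $F$ at most $d$ times. This proof rests on positivity of intersections. It extends to pseudoholomorphic curves by \cite{gro}, but it says nothing about a flexible curve, which may meet the line negatively at any number of non-real points.

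The inequalities of Harnack, Petrovsky and Arnold and the Gudkov--Rokhlin congruence all hold for flexible curves. Viro singled out the consequences of B\'ezout's theorem, of which Theorem \ref{thm:hil} is the first, as the restrictions for which this is not known; see \cite{vir2,dk}. The depth of a nest in a flexible curve can be estimated using the bounds on the number of non-empty ovals due to Arnold \cite{arn} for even $d$ and to Viro and Zvonilov \cite{vz} for odd $d$. Saint-Criq \cite{sc} obtained a further bound for odd $d$ under an extra hypothesis, and pointed out how far such bounds are from those given by B\'ezout's theorem. All of them are quadratic in $d$, and we know of no subquadratic bound on the depth. Seiberg--Witten theory was applied to real curves by Mikhalkin \cite{mik}, who obtained restrictions of a different kind.

In this paper we prove that Theorem \ref{thm:hil} holds without change for flexible curves.

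\begin{theorem}\label{thm:main}
Let $F$ be a flexible curve of degree $d$. Then
\[
h_2(F) \le \frac{d}{2}.
\]
In particular, every nest of $F$ has depth at most $\lfloor d/2 \rfloor$, and if $F$ has a nest of this depth then it has no other ovals.
\end{theorem}

The real schemes of algebraic curves of degree $7$ were classified by Viro \cite{vir1}. Theorem \ref{thm:main} extends the classification to flexible curves, except for one scheme. We use the standard notation, in which $J$ is the one-sided component, an integer $\alpha$ stands for $\alpha$ empty ovals and $1\langle A \rangle$ is an oval surrounding $A$.

\begin{corollary}\label{cor:seven}
The real scheme of a flexible curve of degree $7$ is either one of the $121$ schemes of non-singular algebraic curves of degree $7$, or $\langle J \sqcup 1 \langle 14 \rangle \rangle$.
\end{corollary}

Theorem \ref{thm:main} is the case $n=1$ of a bound for any number of nests:

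\begin{theorem}\label{thm:many}
Let $F$ be a flexible curve of degree $d$ and let $n \ge 1$ be an integer. Then
\[
h_{2n^2}(F) \le \frac{(4n-3)d}{2}.
\]
\end{theorem}

\begin{corollary}\label{cor:many}
A flexible curve of degree $d$ has at most $4d^2/k^2$ pairwise disjoint nests of depth $k$.
\end{corollary}

\begin{example}
Let $p$ be a real polynomial of degree $e$ with $e$ distinct real roots and let $0 < \epsilon_1 < \dots < \epsilon_k$ be small. A small real perturbation of the curve
\[
\prod_{j=1}^k \left( p(x)^2 + p(y)^2 - \epsilon_j \right) = 0
\]
is non-singular of degree $d = 2ek$ and has $e^2 = d^2/(4k^2)$ disjoint nests of depth $k$. So Corollary \ref{cor:many} is optimal up to the constant, even for algebraic curves.
\end{example}

\begin{remark}
Our results settle the question for lines, but not for auxiliary curves of higher degree. In particular we do not obtain the sharp restriction given by a conic through five nests, and we do not decide whether $\langle J \sqcup 1 \langle 14 \rangle \rangle$ is realised by a flexible curve.
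\end{remark}

To prove Theorem \ref{thm:many} we modify $(\CP^2,\conj)$ by surgery, so that each oval in the given nests provides compressing discs for an invariant surface made from $F$. The new $4$-manifold is a connected sum of copies of $S^2 \times S^2$, so its Seiberg--Witten invariants vanish. It is the involution that allows us to bound the genus. Given an orientation-preserving involution $\iota$ of a closed oriented $4$-manifold $X$, let $b_+^{\iota}(X)$ and $b_+^{-\iota}(X)$ be the positive indices of the intersection form on the $+1$ and $-1$ eigenspaces of $\iota^*$ on $H^2(X;\R)$. We call a triple $(X,\iota,c)$ {\em admissible} if:
\begin{itemize}
\item{$X$ is a smooth, closed, oriented, simply connected $4$-manifold,}
\item{$\iota$ is a smooth orientation-preserving involution which has an isolated fixed point, $b_+^{-\iota}(X) = 1$ and $b_+^{\iota}(X) \ge 1$,}
\item{$c \in H^2(X;\mathbb{Z})$ is characteristic, $\iota^* c = -c$ and $c^2 - \sigma(X) \ge 8\, b_+^{\iota}(X)$.}
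\end{itemize}

\begin{theorem}\label{thm:adj}
Let $(X,\iota,c)$ be admissible. Let $\Sigma \subset X$ be a closed, connected, oriented, smoothly embedded surface with $g(\Sigma) \ge 1$ and $[\Sigma]^2 > 0$. Suppose that $\iota$ restricts to a free orientation-reversing involution of $\Sigma$. Then
\[
2g(\Sigma) - 2 \ge [\Sigma]^2 - | c \cdot [\Sigma] |.
\]
\end{theorem}

The proof follows the wall-crossing strategy used by Kronheimer and Mrowka for the Thom conjecture \cite{km}, with Furuta's $\Pin$-equivariant argument \cite{fur} in place of the wall-crossing formula. Combining an involution with charge conjugation is the basis of real Seiberg--Witten theory \cite{tw,nak,kat}, for which an adjunction inequality is proved in \cite{bar}. In that theory the combined symmetry has square $+1$. Here the isolated fixed point forces it to have square $-1$.

\subsection{Conventions}

Manifolds, submanifolds and involutions are smooth, and corners are rounded when necessary. We identify homology and cohomology classes by Poincar\'e duality. An {\em anti-invariant} class or form is one on which $\iota^*$ acts by $-1$.

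\subsection{Structure of the paper}

Section \ref{sec:comp} contains the surgery construction, whose outcome is Lemma \ref{lem:surg}. In Section \ref{sec:adj} we prove an equivariant wall-crossing result (Proposition \ref{prop:wall}) and deduce Theorem \ref{thm:adj}. The results on flexible curves then follow from Lemma \ref{lem:surg}.

\section{Compressing the ovals}\label{sec:comp}

A {\em Real line bundle} over a space with involution is a complex line bundle with an antilinear involution covering the given one. Its invariant sections are called Real. We will use twice that if $S$ is a closed connected oriented surface with an orientation-reversing involution $\iota$, then $(S \setminus \mathrm{Fix}(\iota))/\iota$ is connected. This holds because it is the interior of the connected surface $S/\iota$.

\begin{lemma}\label{lem:sec}
Let $(S,\iota)$ be as above and let $L \to S$ be a Real line bundle of degree $e \ge 0$. Let $\xi_0$ be a nowhere vanishing Real section defined near $\mathrm{Fix}(\iota)$. Then $L$ has a Real section which agrees with $\xi_0$ near $\mathrm{Fix}(\iota)$ and has exactly $e$ zeros, all transverse and positive. In particular, $e$ is even.
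\end{lemma}
\begin{proof}
Since $\iota$ is free away from its fixed set, $\xi_0$ has a Real extension with transverse zeros. The involution reverses the orientations of both base and fibre, so the two zeros in an orbit have the same sign. If there are two orbits of opposite signs, choose a disc in $(S \setminus \mathrm{Fix}(\iota))/\iota$ containing these two and no others. Its preimage consists of two disjoint discs. We cancel the two zeros in one of them and make the corresponding change in the other. After finitely many steps all zeros have the same sign, and their signed count is $e$.
\end{proof}

For the rest of this section $F$ is a flexible curve of degree $d$. Note that $\chi(F) = 3d-d^2$. The next lemma is Klein's congruence.

\begin{lemma}\label{lem:conn}
If the complement in $F$ of a set of $k$ ovals is disconnected, then $d$ is even and $k = d/2 \; ({\rm mod} \; 2)$.
\end{lemma}
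\begin{proof}
In this case $F \setminus \R F$ is disconnected. It double covers a connected surface, so it has two components $F_\pm$, which are exchanged by $\conj$. Every circle of $\R F$ is adjacent to both, so the $k$ ovals make up all of $\R F$. Adding the discs that they bound in $\RP^2$ to $F_+$ gives an integral cycle $C$ with $[F] = [C] - \conj_*[C] = 2[C]$. Hence $d$ is even. Modulo $2$ we have $k = \chi(F_+) = (3d-d^2)/2 = d/2$.
\end{proof}

Let $Q \subset \CP^2$ be the conic $z_0^2+z_1^2+z_2^2 = 0$, which has no real points. Multiplication by $i$ identifies $T\RP^2$ with the normal bundle of $\RP^2$. For $x \in \R F$ we have $T_xF = T_x \R F \oplus i\ell_x$ for some line $\ell_x \subset T_x\RP^2$. Choose a $\conj$-invariant metric on $\CP^2$ for which $F$ is totally geodesic. After rescaling, the exponential map gives a tubular neighbourhood
\[
U = \{ (x,y) \; | \; x \in \RP^2, \; y \in T_x\RP^2, \; |y| \le 1 \}
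\]
of $\RP^2$, disjoint from $Q$, in which $\conj(x,y) = (x,-y)$ and
\[
F \cap U = \{ (x,y) \in U \; | \; x \in \R F, \; y \in \ell_x \}.
\]
By (F4), the line field $\ell$ is homotopic to the tangent line field of $\R F$. So along each oval we can choose a unit vector field $u$ perpendicular to $\ell$, and $u$ has winding number $1$ with respect to a trivialisation of $T\RP^2$ over the disc bounded by the oval.

We first replace $F$ by a surface of twice the degree which has no real points.

\begin{lemma}\label{lem:double}
There are a closed oriented surface $G \subset \CP^2 \setminus \RP^2$ and a number $\epsilon \in (0,1)$ with the following properties:
\begin{itemize}
\item[(1)]{$[G] = 2[F]$, and $\conj$ maps $G$ to itself reversing orientation,}
\item[(2)]{$G$ is a double cover of $F$ branched over $2d^2$ points of $F \setminus \R F$,}
\item[(3)]{for each oval $O$, the annulus $\{ (x,ru(x)) \; | \; x \in O, \; |r| \le \epsilon \}$ meets $G$ exactly in its boundary, which is the preimage of $O$ in $G$,}
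\item[(4)]{at the points $(x,\pm\epsilon u(x))$, the surface $G$ is tangent to the direction $\ell_x$ in the fibre of $U$.}
\end{itemize}
\end{lemma}
\begin{proof}
The normal bundle $\nu$ of $F$ is a Real line bundle of degree $d^2$. Near an oval $O$ take coordinates $(\theta,s)$ on $\RP^2$ with $O = \{s=0\}$. Extend $u$ to an orthonormal frame $(u,u')$ there and write $y = ru+tu'$. In these coordinates $F = \{ s=r=0 \}$, and $\conj$ changes the signs of $r$ and $t$. For a suitable sign of $s$, the normal coordinate $z = s+ir$ gives a Real trivialisation of $\nu$ near $O$. Choose an equivariant tubular neighbourhood of $F$ which is given by these coordinates near each oval.

At a point of $\R F$, call an element of $\nu^{\otimes 2}$ positive if it is the square of a non-zero invariant vector. By Lemma \ref{lem:sec} there is a Real section $\xi$ of $\nu^{\otimes 2}$ which is positive along $\R F$, equals $1$ near each oval, and has exactly $2d^2$ zeros, all transverse and positive. For small $\epsilon > 0$ set
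\[
G = \{ z \in \nu \; | \; z^2 + \epsilon^2 \xi = 0 \}.
\]
The equation is cut out transversally, so $G$ is an embedded oriented surface, and the projection $G \to F$ is an orientation-preserving double cover branched at the zeros of $\xi$. This gives (1) and (2). Positivity of $\xi$ along $\R F$ means that $G$ contains no fixed point of $\conj$. Near an oval we have $G = \{ s = 0, \; r = \pm\epsilon \}$, which gives (3) and (4).
\end{proof}

Suppose that $\Delta$ is an embedded disc in a $4$-manifold which meets a closed oriented surface exactly in $\partial\Delta$ and is nowhere tangent to the surface. We call $\Delta$ a {\em compressing disc} if a normal field of $\partial \Delta$ in the surface extends to a nowhere vanishing normal field of $\Delta$. We can then replace an annular neighbourhood of $\partial\Delta$ in the surface by two parallel copies of $\Delta$. The result is embedded, represents the same homology class, and has Euler characteristic larger by $2$.

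\begin{lemma}\label{lem:surg}
Let $O_1,\dots,O_k$, $k \ge 1$, be distinct ovals of $F$ which lie in a union of $m$ nests and whose complement in $F$ is connected. Then there is a closed, simply connected, spin $4$-manifold $X$ with an orientation-preserving involution $\iota$, containing closed oriented surfaces $Q$ and $\Sigma$, such that:
\begin{itemize}
\item[(1)]{$\iota$ has exactly $2m$ fixed points,}
\item[(2)]{$\sigma(X) = 0$, $b_+^{-\iota}(X) = 1$ and $b_+^{\iota}(X) = m$,}
\item[(3)]{$\iota$ restricts to free orientation-reversing involutions of $Q$ and of $\Sigma$,}
\item[(4)]{$[Q]^2 = 4$, $[Q] \cdot [\Sigma] = 4d$ and $[\Sigma]^2 = 4d^2$,}
\item[(5)]{$\Sigma$ is connected and $2g(\Sigma)-2 = 4d^2-6d-4k > 0$.}
\end{itemize}
\end{lemma}
\begin{proof}
Let $D_j \subset \RP^2$ be the disc bounded by $O_j$. Choose disjoint closed discs $B_1,\dots,B_m \subset \RP^2 \setminus \R F$, one inside the innermost oval of each nest. Let $a(j)$ be the least index $a$ such that $B_a \subset D_j$. If $D_l \subset D_j$, then $a(j) \le a(l)$. So we can number the ovals in such a way that $a(j)$ is non-decreasing and every oval comes before the ovals inside it.

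Take $G$ and $\epsilon$ as in Lemma \ref{lem:double}, and take $\epsilon_0 \in (0,\epsilon)$ such that $G$ is disjoint from $\{ |y| \le \epsilon_0 \}$. Choose radii $0 < r_1 < \dots < r_k < \epsilon_0$ and disjoint closed intervals $I_1,\dots,I_m \subset (0,\epsilon_0)$ with $r_j$ in the interior of $I_{a(j)}$. Choose $\epsilon_1 > 0$ smaller than all points of these intervals.

{\em Construction of $X$.} Let $P = \CP^2 \setminus \{ |y| < \epsilon_1 \}$. It is well known that $P$ is the disc bundle over $Q \cong S^2$ of Euler number $4$. Its double $Z$ is therefore diffeomorphic to $S^2 \times S^2$. Since $\conj$ acts freely on $P$, it doubles to a free involution $\iota$ of $Z$. We regard $P$ as a subset of $Z$, and we write $Q'$ for the copy of $Q$ in the other half.

Identify $B_a$ with the unit disc in $\mathbb{C}$ and trivialise $T\RP^2$ over $B_a$ by a positively oriented orthonormal frame. The set $U_a = \{ (x,y) \; | \; x \in B_a, \; |y| \in I_a \} \subset P$ is parametrised by
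\begin{equation}\label{equ:frame}
S^1 \times (B_a \times I_a) \to U_a, \qquad (\zeta,w,r) \mapsto (\zeta w, r\zeta),
\end{equation}
and in these coordinates
\begin{equation}\label{equ:inv}
\iota(\zeta,w,r) = (-\zeta,-w,r).
\end{equation}
Let $X$ be obtained from $Z$ by replacing each $U_a$ with $D^2 \times \partial(B_a \times I_a)$, using (\ref{equ:frame}). This is surgery on $m$ circles, so $X$ is simply connected, $\sigma(X) = 0$ and $b_2(X) = 2m+2$. Formula (\ref{equ:inv}) extends $\iota$ to $X$. The fixed points are given by $\zeta = w = 0$ and $r \in \partial I_a$, which proves (1). By the Lefschetz formula, $\iota^*$ has trace $2m-2$ on $H^2(X;\R)$, so its $-1$ eigenspace has dimension $2$. This eigenspace contains $[Q]$ and $[Q']$, whose squares are $4$ and $-4$. This proves (2).

We claim that $X$ is spin. The core of $U_a$ is a meridian of $\RP^2$. We recover $\CP^2$ from $P$ by attaching a $2$-handle along this meridian, pushed into $\partial P$, with the framing $(\zeta,w,r) \mapsto (w,r\zeta)$, followed by a $3$-handle and a $4$-handle. Since $\CP^2$ is not spin, the spin structure of $P$ does not extend over a $2$-handle with this framing. The framing (\ref{equ:frame}) differs from it by one full rotation of $B_a$, that is, by the generator of $\pi_1(SO(3))$. Hence the spin structure of $Z$ does extend over the surgeries that we performed.

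{\em The compressing discs.} The surface $G$ is disjoint from the sets $U_a$, so it lies in $X$. Fix $j$ and put $a = a(j)$. Since $u$ has winding number $1$ along $O_j$, it extends to a unit vector field $u_j$ on the annulus $D_j \setminus \mathrm{int}(B_a)$ which equals $x/|x|$ along $\partial B_a$. Define $\Delta_j = \Delta'_j \cup \Delta''_j \cup \Delta'''_j$, where
\begin{align*}
\Delta'_j &= \{ (x,ru(x)) \; | \; x \in O_j, \; r_j \le r \le \epsilon \}, \\
\Delta''_j &= \{ (x,r_ju_j(x)) \; | \; x \in D_j \setminus \mathrm{int}(B_a) \}, \\
\Delta'''_j &= D^2 \times \{ (1,r_j) \} \subset D^2 \times \partial(B_a \times I_a).
\end{align*}
The annulus $\Delta'_j$ lies over $O_j$, so it misses every $U_b$. The annulus $\Delta''_j$ misses $U_b$ for $b \neq a$, because $r_j \notin I_b$. It meets $U_a$ in the circle $\{ (\zeta, r_j\zeta) \}$, which is the boundary of $\Delta'''_j$. So $\Delta_j$ is an embedded disc in $X$. By Lemma \ref{lem:double} and the choice of $\epsilon_0$, it meets $G$ exactly in its boundary and is not tangent to $G$.

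Let $Y$ be the vector field which generates rotation in the fibres of $U$ over $D_j$, for the orientation of $D_j$ determined by $B_a$. It is nowhere tangent to $\Delta'_j$ or $\Delta''_j$, and along their common boundary it is not in the span of their tangent planes. In the coordinates (\ref{equ:frame}) we have $Y = (i\zeta,-iw,0)$. This formula extends $Y$ over $\Delta'''_j$. Since $w = 1$ there, $Y$ is again nowhere tangent to the disc, including along the corner with $\Delta''_j$. By Lemma \ref{lem:double}(4), $Y$ is tangent to $G$ along $\partial\Delta_j$. Thus $\Delta_j$ is a compressing disc for $G$, and so is $\iota(\Delta_j)$.

We check that these $2k$ discs are pairwise disjoint. The third pieces correspond to the distinct points $(\pm 1,r_j)$, so we need only consider the first two pieces. For $\Delta_j$ and $\iota(\Delta_j)$, these point in opposite directions in each fibre of $U$. Now let $j \neq l$. The first pieces with indices $j$ and $l$ lie over different ovals, and the second pieces lie at different values of $|y|$. If $\Delta'_l$ met $\Delta''_j$ or $\iota(\Delta''_j)$, then $O_l$ would lie inside $O_j$. But then $j < l$, so $|y| \ge r_l > r_j$ on $\Delta'_l$, a contradiction.

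{\em Construction of $\Sigma$.} Compress $G$ along each $\Delta_j$ and, symmetrically, along each $\iota(\Delta_j)$. Call the result $\Sigma$. Then (3) holds. We have $[\Sigma] = [G]$, and the intersection numbers of $G$ and $Q$ are the same in $X$ as in $\CP^2$, which gives (4).

Let $F'$ be the abstract closed surface obtained by cutting $F$ along $O_1,\dots,O_k$ and capping off with discs. It is connected by hypothesis. The boundaries of the $2k$ compressing discs form the preimage in $G$ of these ovals, so $\Sigma$ is a double cover of $F'$ branched over $2d^2$ points. Hence $\Sigma$ is connected and
\[
2g(\Sigma)-2 = 2d^2 - 2\chi(F') = 2d^2 - 2(3d-d^2+2k) = 4d^2-6d-4k.
\]
Since $F$ contains a non-separating circle, $d \ge 3$. As $\chi(F') \le 2$, this number is positive, which proves (5).
\end{proof}

\section{An equivariant adjunction inequality}\label{sec:adj}

Let $\Pin = S^1 \cup jS^1 \subset \mathbb{H}$. We write $\mathbb{H}$ for its standard representation, $\R$ for the trivial representation and $\widetilde{\R}$ for the line on which $S^1$ acts trivially and $j$ acts by $-1$. The one-point compactification of a representation $V$ is denoted by $S^V$. The following lemma is due to Furuta \cite{fur}. We include the short proof given by Bryan \cite{bry}.

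\begin{lemma}\label{lem:bu}
Let $V = \mathbb{H}^{p+q} \oplus \widetilde{\R}^{\alpha} \oplus \R^{\beta}$ and $W = \mathbb{H}^{p} \oplus \widetilde{\R}^{\alpha+m} \oplus \R^{\beta}$, where $m \ge 1$. If there is a pointed $\Pin$-equivariant map $f : S^V \to S^W$ which has degree $\pm 1$ on the $\Pin$-fixed spheres, then $m > 2q$.
\end{lemma}
\begin{proof}
View $f \wedge f$ as a map between the spheres of the complexified representations. In equivariant $K$-theory it pulls back the Bott class to $\gamma$ times the Bott class, for some $\gamma \in R(\Pin)$. The character formula of tom Dieck \cite{td} expresses $\mathrm{tr}_g(\gamma)$ as the degree of $f \wedge f$ on the $g$-fixed spheres, multiplied by the ratio of the determinants of $1-g$ on the orthogonal complements of the fixed spaces in $W_\mathbb{C}$ and $V_\mathbb{C}$. The degree is zero if the fixed spheres have different dimensions. This is the case for $g \in S^1 \setminus \{1\}$, so $\gamma$ restricts to zero on $S^1$. Therefore $\gamma$ is an integer multiple of $1 - \widetilde{\R}_\mathbb{C}$ and $\mathrm{tr}_j(\gamma)$ is an even integer. On the other hand, the formula gives $\mathrm{tr}_j(\gamma) = 2^{m-2q}$.
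\end{proof}

Let $(M,\iota,c)$ be admissible and fix an anti-invariant class $h$ with $h^2 > 0$. Since $b_+^{-\iota}(M) = 1$, each $\iota$-invariant metric $g$ has a unique anti-invariant self-dual harmonic form $\omega_g$ with $\omega_g \cdot h = 1$, and it depends continuously on $g$. Let $\mathfrak{s}$ be the unique spin$^c$-structure with $c_1(\mathfrak{s}) = c$. We use the basic analysis of the Seiberg--Witten equations as found in \cite{mor}.

\begin{proposition}\label{prop:wall}
Let $g_0,g_1$ be $\iota$-invariant metrics on $M$ with $c \cdot \omega_{g_0} < 0 < c \cdot \omega_{g_1}$. Then the unperturbed Seiberg--Witten equations for $(M,\mathfrak{s})$ have a solution for at least one of $g_0,g_1$.
\end{proposition}
\begin{proof}
We first construct a $\Pin$ symmetry. Since $\iota^*\mathfrak{s}$ is the conjugate of $\mathfrak{s}$, the involution lifts to an antilinear isometry $\rho$ of the spinor bundles $S^\pm$ which is compatible with Clifford multiplication. Then $\rho^2$ is a gauge transformation. At an isolated fixed point $x_0$ we have $d\iota = -1$, so $\rho$ commutes with the action of $2$-forms on $S^+_{x_0}$, that is, with $\mathfrak{su}(2)$. An antilinear isometry of $\mathbb{C}^2$ commuting with $\mathfrak{su}(2)$ has square $-1$. As $M$ is simply connected, we can write $\rho^2 = -e^{i\psi}$ with $\psi(x_0) = 0$. Since $\rho$ is antilinear and commutes with $\rho^2$, we have $\psi \circ \iota = -\psi$. Replacing $\rho$ by $e^{-i\psi/2}\rho$, we obtain $\rho^2 = -1$.

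Thus $\rho$ and the constant gauge transformations generate an action of $\Pin$, which preserves the equations for any invariant metric. It makes the spaces of spinors quaternionic. On imaginary forms $S^1$ acts trivially and $j$ acts by $-\iota^*$. So the space of imaginary self-dual harmonic forms is $iH^+ \cong \R \oplus \widetilde{\R}^m$, where $m = b_+^{\iota}(M)$. The quaternionic index $q$ of the Dirac operator satisfies
\begin{equation}\label{equ:index}
2q = \frac{c^2-\sigma(M)}{8} \ge m.
\end{equation}

Set $g_t = (1-t)g_0+tg_1$ and fix a $\rho$-invariant connection $A$ on the determinant line. There is a unique connection $A_t$ with $g_t$-harmonic curvature such that $A_t - A$ is $g_t$-coclosed. By uniqueness it is $\rho$-invariant, and
\begin{equation}\label{equ:curv}
F_{A_t}^+ = -2\pi i \, \frac{c \cdot \omega_{g_t}}{\omega_{g_t} \cdot \omega_{g_t}} \, \omega_{g_t}.
\end{equation}
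Let $\mathcal{E}_t$ be the $L^2_4$ completion of the space of pairs $(\Phi,a)$, where $\Phi$ is a positive spinor and $a$ is a coclosed imaginary $1$-form. Let $\mathcal{F}_t$ be the $L^2_3$ completion of $\Gamma(S^-) \oplus d^+(i\Omega^1) \oplus iH^+$. These are $\Pin$-Hilbert bundles over $[0,1]$. We identify each $\mathcal{F}_t$ with a fixed space $\mathcal{F}$, equivariantly and respecting the three summands. The Seiberg--Witten map is $\mu_t = l_t + \kappa_t$, where
\[
l_t(\Phi,a) = (D_{A_t}\Phi, \, d^+a), \qquad \kappa_t(\Phi,a) = \left( \tfrac{1}{2} a \cdot \Phi, \; F_{A_t}^+ - \tau(\Phi) \right)
\]
and $\tau$ is the usual quadratic term. The $l_t$ are Fredholm and $\kappa$ takes bounded sets to precompact sets, so $\mu$ is proper on closed bounded sets. By the compactness theorem, the zeros of $\mu_t$ are bounded uniformly in $t$.

Suppose that there are no solutions for $t = 0$ or $t = 1$. Let $\mathcal{B} \to [0,1]$ be the bundle of closed balls in $\mathcal{E}_t$ of a sufficiently large radius, and let $\partial\mathcal{B}$ be the union of the sphere bundle and the two end balls. Then $\mu$ has no zeros on $\partial\mathcal{B}$, so $\| \mu \| \ge 2\delta$ on $\partial\mathcal{B}$ for some $\delta > 0$.

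We now take a finite-dimensional approximation as in \cite{fur,bf}. Choose a finite-dimensional subrepresentation $W \subset \mathcal{F}$ which is a sum of subspaces of the three summands, contains $iH^+$, is transverse to every $l_t$, and comes within distance $\delta$ of every point of $\kappa(\mathcal{B})$. The spaces $V_t = l_t^{-1}(W)$ form an equivariant vector bundle over $[0,1]$, which is necessarily trivial. Since $b_1(M) = 0$, the operator $d^+$ is injective on coclosed forms. So for some $p,\alpha,\beta$ we have
\[
V_t \cong \mathbb{H}^{p+q} \oplus \widetilde{\R}^{\alpha} \oplus \R^{\beta}, \qquad W \cong \mathbb{H}^{p} \oplus \widetilde{\R}^{\alpha+m} \oplus \R^{\beta+1}.
\]
Consider the equivariant map $l + \mathrm{pr}_W \kappa$ on the ball bundle of the $V_t$. It takes values in $W$ and differs from $\mu$ by at most $\delta$, so it has norm at least $\delta$ on the boundary. Collapsing this boundary, and the complement of the open $\delta$-ball in $W$, we get an equivariant map
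\[
f : S^{V_0 \oplus \R} \to S^W,
\]
where the extra coordinate is $t$. On the $\Pin$-fixed set we have $\Phi = 0$, and the map is $(t,a) \mapsto (d^+a, F^+_{A_t})$. The first component is a linear isomorphism $\R^\beta \to \R^\beta$ for each $t$. By (\ref{equ:curv}), the second component lies in a line and has opposite signs at $t=0$ and $t=1$. So $f$ has degree $\pm 1$ on the fixed spheres. Lemma \ref{lem:bu} gives $m > 2q$, contradicting (\ref{equ:index}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adj}]
Write $N = [\Sigma]^2$ and suppose to the contrary that
\begin{equation}\label{equ:viol}
N - |c \cdot [\Sigma]| > 2g(\Sigma)-2 \ge 0.
\end{equation}
By Lemma \ref{lem:sec}, $N$ is even. Let $M = X \#^N \overline{\CP^2}$, where the sums are taken at $N/2$ free orbits disjoint from $\Sigma$. The involution extends to $M$ by exchanging the new summands in pairs. Orient the exceptional spheres so that the sum $E$ of their classes is anti-invariant, and put $\hat{c} = c-E$. Then $\hat{c}^2 - \sigma(M) = c^2-\sigma(X)$, so $(M,\iota,\hat{c})$ is admissible. We take $h = [\Sigma]$.

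Tubing $\Sigma$ equivariantly to the exceptional spheres, with either orientation, gives two surfaces $\Sigma_\pm$ of genus $g(\Sigma)$ with
\[
[\Sigma_\pm] = [\Sigma] \pm E, \qquad [\Sigma_\pm]^2 = 0, \qquad \hat{c} \cdot [\Sigma_\pm] = c \cdot [\Sigma] \pm N.
\]
On each of them $\iota$ acts freely and reverses orientation. By Lemma \ref{lem:sec}, $\Sigma_\pm$ has a neighbourhood $\Sigma_\pm \times D^2$ in which $\iota(x,z) = (\iota x,\bar{z})$. Give $\Sigma_\pm$ an invariant metric of constant curvature and area $1$, and give $S^1$ length $1$. For each sign there is a family of invariant metrics $g^\pm_R$ on $M$ which contain a product neck $\Sigma_\pm \times S^1 \times [0,R]$ and are independent of $R$ outside the neck.

We claim that for large $R$ the Seiberg--Witten equations for $\hat{c}$ and $g^\pm_R$ have no solutions. Let $s$ be the scalar curvature. Any solution satisfies the standard estimate $\| F_A^+ \|^2_{L^2} \le \frac{1}{8}\| s \|^2_{L^2}$. On the neck $s = -4\pi(2g(\Sigma)-2)$, so
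\[
\| F_A \|^2_{L^2} = 2\| F_A^+ \|^2_{L^2} - 4\pi^2\hat{c}^2 \le 4\pi^2 (2g(\Sigma)-2)^2 R + C
\]
for a constant $C$ independent of $R$. The Cauchy--Schwarz inequality on each copy of $\Sigma_\pm$ in the neck gives
\[
\| F_A \|^2_{L^2} \ge 4\pi^2 (\hat{c} \cdot [\Sigma_\pm])^2 R.
\]
By (\ref{equ:viol}) these bounds are incompatible for large $R$, which proves the claim.

It remains to find the sign of $\hat{c} \cdot \omega_R$, where $\omega_R = \omega_{g_R^\pm}$. The anti-invariant part of $H^2(M;\R)$ is Lorentzian. So the set of anti-invariant classes $v$ with $v \cdot h = 1$ and $v^2 \ge 0$ is compact, and on it $v^2 \le 1/N$. Using Cauchy--Schwarz again,
\[
R \, (\omega_R \cdot [\Sigma_\pm])^2 \le \| \omega_R \|^2_{L^2} = \omega_R \cdot \omega_R \le 1/N.
\]
Hence any limit point of $[\omega_R]$ as $R \to \infty$ has non-negative square and is orthogonal to the null vector $[\Sigma_\pm]$. It is therefore a multiple of $[\Sigma_\pm]$, and by the normalisation it equals $[\Sigma_\pm]/N$. So
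\[
\hat{c} \cdot \omega_R \to \frac{c \cdot [\Sigma] \pm N}{N}.
\]
By (\ref{equ:viol}) this limit has the sign $\pm$. For large $R$, the metrics $g_R^-$ and $g_R^+$ contradict Proposition \ref{prop:wall}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:many}]
Suppose that $h_{2n^2}(F) > (4n-3)d/2$. Then we can choose exactly
\[
k = \left\lfloor \frac{(4n-3)d}{2} \right\rfloor + 1
\]
ovals lying in a union of $m$ nests, where $1 \le m \le 2n^2$. If $d$ is even, then $k = d/2+1 \; ({\rm mod} \; 2)$. So for any $d$, Lemma \ref{lem:conn} shows that the complement of these ovals in $F$ is connected.

Let $X,\iota,Q,\Sigma$ be as in Lemma \ref{lem:surg} and put $c = 2n[Q]$. This class is anti-invariant, and it is characteristic because $X$ is spin. Moreover $c^2-\sigma(X) = 16n^2 \ge 8m$. So $(X,\iota,c)$ is admissible, and Theorem \ref{thm:adj} gives
\[
4d^2-6d-4k \ge 4d^2 - 8nd.
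\]
That is, $2k \le (4n-3)d$, contrary to the choice of $k$. This proves Theorem \ref{thm:many}, and the case $n=1$ is the inequality of Theorem \ref{thm:main}. The last assertion of Theorem \ref{thm:main} follows because a single oval is a nest.
\end{proof}

\begin{remark}
Some features of the argument deserve comment.
\begin{itemize}
\item{Connectedness of $F$ cannot be dropped. Near any circle in $\RP^2 \setminus \R F$ which bounds a disc there is a thin invariant null-homologous torus, satisfying (F4), whose real part consists of two parallel ovals. Adding such tori creates arbitrarily deep nests without changing $[F]$ or $\chi(F)$.}
\item{Passing from $\CP^2$ to $Z$ is the inverse of the rational blow-down of a sphere of square $-4$ \cite{fs}. Its purpose is to remove the fixed surface and to make the surgeries spin, so that $X$ has an anti-invariant characteristic class.}
\item{One surgery compresses a whole nest, whatever its depth. That a single extra summand can lower the genus by an unbounded amount was observed for $\CP^2 \# \CP^2$ in \cite{mmrs}. Wall-crossing has been used to bound genera in manifolds with vanishing Seiberg--Witten invariants by Strle \cite{str} and Konno \cite{kon}, who consider configurations of surfaces rather than a symmetry.}
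\item{The sharpness for $n=1$ has a geometric explanation. The fibres of $P \to Q$ are the halves of the real lines. They are parametrised by a $2$-sphere on which $\conj$ acts antipodally, just as $j$ acts on the sphere of complex lines in $\mathbb{H}$. An odd map from $S^2$ to $\R^m$ must have a zero exactly when $m \le 2$, and this corresponds to the existence of a real line through two points.}
\end{itemize}
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:seven}]
A flexible curve of degree $7$ has exactly one one-sided component and, by Harnack's inequality, at most $15$ ovals \cite{vir2}. By Theorem \ref{thm:main}, $h_2(F) \le 3$. So if $F$ has two non-empty ovals, then one lies inside the other and the scheme is $\langle J \sqcup 1\langle 1 \langle 1 \rangle \rangle \rangle$. Otherwise the scheme is $\langle J \sqcup \alpha \rangle$ with $0 \le \alpha \le 15$, or $\langle J \sqcup \alpha \sqcup 1\langle \beta \rangle \rangle$ with $\alpha \ge 0$, $\beta \ge 1$ and $\alpha+\beta \le 14$. This leaves $1+16+105 = 122$ schemes. By \cite{vir1}, all of them except $\langle J \sqcup 1\langle 14 \rangle \rangle$ are realised by algebraic curves.
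\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:many}]
Suppose that $F$ has $m \ge 1$ pairwise disjoint nests of depth $k$. Theorem \ref{thm:many} with $n = \lceil \sqrt{m/2} \, \rceil$ gives
\[
mk \le h_m(F) \le \left( \sqrt{2m} + \tfrac{1}{2} \right) d \le 2\sqrt{m} \, d.
\]
Hence $m \le 4d^2/k^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arn} V. I. Arnold, On the arrangement of ovals of real plane algebraic curves, involutions of four-dimensional smooth manifolds, and the arithmetic of integral quadratic forms. {\em Funct. Anal. Appl.} {\bf 5} (1971), 169--176.

\bibitem{bar} D. Baraglia, An adjunction inequality for Real embedded surfaces. Preprint (2025).

\bibitem{bf} S. Bauer, M. Furuta, A stable cohomotopy refinement of Seiberg--Witten invariants: I. {\em Invent. Math.} {\bf 155} (2004), 1--19.

\bibitem{bry} J. Bryan, Seiberg--Witten theory and $\mathbb{Z}/2^p$ actions on spin $4$-manifolds. {\em Math. Res. Lett.} {\bf 5} (1998), 165--183.

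\bibitem{dk} A. Degtyarev, V. Kharlamov, Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin. {\em Russian Math. Surveys} {\bf 55} (2000), 735--814.

\bibitem{td} T. tom Dieck, {\em Transformation groups and representation theory}. Lecture Notes in Math. {\bf 766}, Springer, 1979.

\bibitem{fs} R. Fintushel, R. J. Stern, Rational blowdowns of smooth $4$-manifolds. {\em J. Differential Geom.} {\bf 46} (1997), 181--235.

\bibitem{fur} M. Furuta, Monopole equation and the $\frac{11}{8}$-conjecture. {\em Math. Res. Lett.} {\bf 8} (2001), 279--291.

\bibitem{gro} M. Gromov, Pseudo holomorphic curves in symplectic manifolds. {\em Invent. Math.} {\bf 82} (1985), 307--347.

\bibitem{hil} D. Hilbert, \"Uber die reellen Z\"uge algebraischer Curven. {\em Math. Ann.} {\bf 38} (1891), 115--138.

\bibitem{kat} Y. Kato, Nonsmoothable actions of $\mathbb{Z}_2 \times \mathbb{Z}_2$ on spin four-manifolds. {\em Topology Appl.} {\bf 307} (2022).

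\bibitem{kon} H. Konno, Bounds on genus and configurations of embedded surfaces in $4$-manifolds. {\em J. Topol.} {\bf 9} (2016), 1130--1152.

\bibitem{km} P. B. Kronheimer, T. S. Mrowka, The genus of embedded surfaces in the projective plane. {\em Math. Res. Lett.} {\bf 1} (1994), 797--808.

\bibitem{mmrs} M. Marengon, A. N. Miller, A. Ray, A. I. Stipsicz, A note on surfaces in $\CP^2$ and $\CP^2 \# \CP^2$. {\em Proc. Amer. Math. Soc. Ser. B} {\bf 11} (2024).

\bibitem{mik} G. Mikhalkin, Adjunction inequality for real algebraic curves. {\em Math. Res. Lett.} {\bf 4} (1997), 45--52.

\bibitem{mor} J. W. Morgan, {\em The Seiberg--Witten equations and applications to the topology of smooth four-manifolds}. Math. Notes {\bf 44}, Princeton University Press, 1996.

\bibitem{nak} N. Nakamura, $\mathrm{Pin}^-(2)$-monopole equations and intersection forms with local coefficients of four-manifolds. {\em Math. Ann.} {\bf 357} (2013), 915--939.

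\bibitem{sc} A. Saint-Criq, A Viro--Zvonilov-type inequality for Q-flexible curves of odd degree. arXiv:2212.05323.

\bibitem{str} S. Strle, Bounds on genus and geometric intersections from cylindrical end moduli spaces. {\em J. Differential Geom.} {\bf 65} (2003), 469--511.

\bibitem{tw} G. Tian, S. Wang, Orientability and real Seiberg--Witten invariants. {\em Internat. J. Math.} {\bf 20} (2009), 573--604.

\bibitem{vir1} O. Ya. Viro, Curves of degree $7$, curves of degree $8$, and the Ragsdale conjecture. {\em Soviet Math. Dokl.} {\bf 22} (1980), 566--570.

\bibitem{vir2} O. Ya. Viro, Progress in the topology of real algebraic varieties over the last six years. {\em Russian Math. Surveys} {\bf 41} (1986), no. 3, 55--82.

\bibitem{vz} O. Ya. Viro, V. I. Zvonilov, An inequality for the number of nonempty ovals of a curve of odd degree. {\em St. Petersburg Math. J.} {\bf 4} (1993), 539--548.

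\end{thebibliography}

\end{document}
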